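\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}_\mu}
\newcommand{\X}{\mathcal{X}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Id}{\mathrm{Id}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\sd}{sd}
\DeclareMathOperator{\TV}{TV}

\title{The Exact Asymptotic Price of Differential Privacy\\ and a Pseudo Posterior Mechanism That Attains It}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We develop a H\'ajek--Le Cam efficiency theory for differential privacy with a trusted curator. For every regular parametric model we identify the asymptotic covariance matrices that a mechanism can attain under $(\mu/\sqrt n)$-Gaussian differential privacy. This is the scale at which posterior draws operate and at which privacy and sampling error are comparable. We obtain exact local minimax constants for every positive definite quadratic loss and, for a scalar target, for every bounded symmetric monotone loss. The lower bounds apply to all mechanisms, including those that are private only on typical databases, provided the failure probability is $o(n^{-1/2})$. They are false at failure probability $O(n^{-1/2})$. The bounds are attained under a worst-case guarantee by one draw from a Gaussian pseudo posterior, with no truncation of the data. For a scalar parameter the optimal influence function is unique and comes from record-indexed likelihood weights in $(0,1]$. Finally, we determine the largest private synthetic database that is asymptotically indistinguishable from a real sample. It has $c_\mu n$ records, for an explicit constant $c_\mu$.
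\end{abstract}

\section{Introduction}\label{sec:intro}

An agency that publishes synthetic data in place of $n$ confidential records needs to know how much information can survive a formal privacy guarantee, and which synthesizer preserves the most. Without privacy, the Fisher information gives a limit that no procedure can beat and that a Bayesian posterior attains. This paper finds the corresponding limit under differential privacy.

\subsection{Differential Privacy}

We use the Gaussian form (Dong et al., 2022) of differential privacy (Dwork et al., 2006). Let $\Phi$ be the standard normal distribution function and put $G_\mu(p)=\Phi(\Phi^{-1}(p)+\mu)$. For two laws on a standard Borel space, set
\[
\delta_\mu(Q,Q')=\sup_E\{Q'(E)-G_\mu(Q(E))\}\in[0,1].
\]

\begin{definition}[Gaussian Differential Privacy]
A mechanism $M$ is $\mu$-GDP if $\delta_\mu(M(\mathbf x),M(\mathbf x'))=0$ for all databases $\mathbf x,\mathbf x'\in\X^n$ that differ in one record.
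\end{definition}

A normal draw with fixed covariance is $\mu$-GDP if one record moves its mean by at most $\mu$ in Mahalanobis distance. A posterior has spread of order $n^{-1/2}$, and a typical record moves its center by order $1/n$. The privacy loss of a posterior draw is therefore typically of order $n^{-1/2}$. We study mechanisms that are $(\mu/\sqrt n)$-GDP for a fixed $\mu\in(0,\infty)$. Larger budgets correspond to $\mu\to\infty$, where privacy has no first-order cost (compare Smith, 2011).

Dimitrakakis et al.\ (2017) and Wang et al.\ (2015) show that a posterior draw is private when the log-likelihood is bounded, and tune the guarantee with one weight shared by all records. Such draws lose efficiency (Foulds et al., 2016). Savitsky et al.\ (2022) give each record its own weight and sample from the pseudo posterior
\begin{equation}\label{eq:pp}
\xi^{\boldsymbol\alpha}(\theta\mid\mathbf x)\propto \xi(\theta)\prod_{i=1}^n p_\theta(x_i)^{\alpha_i}.
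\end{equation}
Their guarantee is asymptotic, in that it may fail on a set of databases whose probability tends to zero. They find empirically that record-indexed weights outperform a common weight. This leaves open which weights are best, whether some other mechanism is better still, and what the asymptotic relaxation gains.

The general theory does not settle these questions. Afzali et al.\ (2026) prove that every learnable class of distributions is privately learnable. Chaudhuri and Hsu (2012) and Cai et al.\ (2021) give lower bounds on rates. Canonne et al.\ (2019) for simple tests, and McMillan et al.\ (2022) for one-parameter exponential families, obtain optimality up to constant factors by clipping. Nikolov and Tang (2024) show that correlated Gaussian noise is optimal or nearly so among unbiased mechanisms for a mean. Steinberger (2024) gives an exact efficiency theory for the local model, in which each respondent randomizes a record. We are not aware of such a theory for a trusted curator.

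We prove exact lower bounds for all mechanisms and attain them with a pseudo posterior. The optimization problem in the bounds is, for a scalar parameter, the mean squared error problem of robust statistics on total variation neighborhoods (Rieder, 1994), and its clipped solution goes back to Huber (1965). Bounded influence has long been used to build private estimators (Dwork and Lei, 2009; Avella-Medina, 2021). What is new is that no private mechanism of any kind can do better. The proofs combine the H\'ajek projection, the integration by parts behind the van Trees inequality (Gill and Levit, 1995), and an isoperimetric argument modeled on Bobkov (1997).

Section~\ref{sec:theory} states the lower bounds. Section~\ref{sec:compute} constructs the mechanism and derives the optimal weights. Section~\ref{sec:local} compares local and global guarantees. Section~\ref{sec:app} applies the theory to synthetic databases, and Section~\ref{sec:conclusion} concludes. All proofs are in Appendix~\ref{app}.

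\section{An Efficiency Bound for Private Mechanisms}\label{sec:theory}

\subsection{Preliminaries}

The records $X=(X_1,\dots,X_n)$ are independent draws from $P_\theta$, which has density $p_\theta$ with respect to a $\sigma$-finite measure $\nu$ on $\X$. We write $Pg=\int g\,dP$ and $\osc(g)=\sup g-\inf g$.

\begin{assumption}[Regular model]\label{ass:reg}
The set $\Theta\subset\R^k$ is open and $\theta\mapsto P_\theta$ is one-to-one. The map $\theta\mapsto\sqrt{p_\theta}$ is continuously differentiable into $L^2(\nu)$, with derivative $\frac12 s_\theta\sqrt{p_\theta}$. The information matrix $I_\theta=P_\theta s_\theta s_\theta^\top$ is nonsingular.
\end{assumption}

This assumption is in force throughout. It places no bound on the data, the likelihood or the score. For a fixed $\theta_0$, put $\theta_{n,h}=\theta_0+h/\sqrt n$, and use the subscripts $0$ and $n,h$ for quantities evaluated at $\theta_0$ and $\theta_{n,h}$.

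Our lower bounds need only a weak guarantee, in the style of random differential privacy (Hall et al., 2013).

\begin{definition}[Asymptotic Privacy]\label{def:asy}
Let $X'$ be $X$ with a uniformly chosen record replaced by a fresh draw from $P_\theta$, and let
\[
\pi_n(\theta)=\E_\theta\,\delta_{\mu/\sqrt n}\big(M_n(X),M_n(X')\big).
\]
The mechanisms $M_n$ are asymptotically $\mu$-private at $\theta_0$ if $\sup_{|h|\le R}\pi_n(\theta_{n,h})=o(n^{-1/2})$ for every $R$.
\end{definition}

A $(\mu/\sqrt n)$-GDP mechanism has $\pi_n=0$. The next set takes the place of the inverse Fisher information.

\begin{definition}[Feasible Covariances]
Let $\psi:\X\to\R^k$ be bounded and measurable, and let $N$ be a positive semidefinite matrix. The pair $(\psi,N)$ is feasible at $\theta$ if
\begin{equation}\label{eq:feas}
P_\theta\psi=0,\qquad P_\theta\psi s_\theta^\top=\Id,\qquad \osc(a^\top\psi)\le\mu\sqrt{a^\top Na}\quad\text{for all }a\in\R^k.
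\end{equation}
We define $\C(\theta)=\{P_\theta\psi\psi^\top+N:(\psi,N)\text{ is feasible at }\theta\}$.
\end{definition}

Here $\psi$ plays the role of an influence function and $N$ that of a noise covariance. The set $\C(\theta)$ is nonempty, as one sees by truncating, centering and rescaling the score. It is closed upward in the positive semidefinite order, because $N$ can be increased.

\subsection{Main Results}

An estimator $T_n$ is any measurable function of the output of $M_n$.

\begin{theorem}[Efficiency bound]\label{th:vector}
Let $M_n$ be asymptotically $\mu$-private at $\theta_0$.
\begin{enumerate}
\item[(a)] Suppose that under $\theta_{n,h}$, for every fixed $h$, $\sqrt n(T_n-\theta_{n,h})$ converges weakly to the same law $L$. If $\int yy^\top dL(y)$ is finite, it lies in the closure of $\C(\theta_0)$.
\item[(b)] For every positive definite $W$,
\[
\sup_{R,B}\ \liminf_{n}\ \inf_{T_n}\ \sup_{|h|\le R}\E_{n,h}\min\big\{B,\ n(T_n-\theta_{n,h})^\top W(T_n-\theta_{n,h})\big\}\ \ge\ V_W(\theta_0),
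\]
where $V_W(\theta)=\inf\{\tr(W\Sigma):\Sigma\in\C(\theta)\}$.
\end{enumerate}
\end{theorem}

For a scalar target $a^\top\theta$ with $a\neq0$, the remaining coordinates are nuisance parameters. Define, over bounded real $\phi$,
\begin{equation}\label{eq:va}
v_a(\theta)=\inf\Big\{P_\theta\phi^2+\frac{\osc(\phi)^2}{\mu^2}:\ P_\theta\phi=0,\ P_\theta\phi s_\theta=a\Big\}.
\end{equation}
In this case one normal law is the limit for all losses at once.

\begin{theorem}[All symmetric losses]\label{th:scalar}
Let $M_n$ be asymptotically $\mu$-private at $\theta_0$. Let $\ell$ be bounded and nondecreasing on $[0,\infty)$ with $\ell(0)=0$, and let $Z\sim\N(0,1)$. Then
\[
\sup_{R}\ \liminf_{n}\ \inf_{T_n}\ \sup_{|h|\le R}\E_{n,h}\,\ell\big(\sqrt n\,|T_n-a^\top\theta_{n,h}|\big)\ \ge\ \E\,\ell\big(\sqrt{v_a(\theta_0)}\,|Z|\big).
\]
\end{theorem}

Theorem~\ref{th:vector} also holds for mechanisms that are $\mu^2/(2n)$-zero-concentrated differentially private (zCDP; Bun and Steinke, 2016). See the remark after its proof. The mechanisms constructed below satisfy this guarantee too, so the constants in Theorems~\ref{th:vector} and~\ref{th:synth} are also exact for zCDP.

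\section{Computing an Efficient Pseudo Posterior}\label{sec:compute}

Fix a compact set $K\subset\Theta$ and target covariances $\Sigma_t\in\C(t)$ that are bounded over $t\in K$. Split the records into blocks of sizes $n_1=o(n)$ and $n_2=n-n_1$.

\begin{enumerate}
\item Compute a private pilot value.
\begin{enumerate}
\item Choose a bounded $F:\X\to\R^d$ such that $|\theta-\theta'|\le C|P_\theta F-P_{\theta'}F|$ on $K$ for some $C$. Let $D$ be the diameter of its range. Lemma~\ref{lm:pilot} shows that such an $F$ exists.
\item Draw $\hat F\sim\N\big(n_1^{-1}\sum_{i\le n_1}F(x_i),\ nD^2(\mu n_1)^{-2}\Id\big)$.
\item Let $t=t_n$ minimize $|P_tF-\hat F|$ over a finite $(1/n)$-net of $K$.
\end{enumerate}
\item Draw the parameter.
\begin{enumerate}
\item Take a pair $(\psi_t,N_t)$, feasible at $t$, with $P_t\psi_t\psi_t^\top+N_t=\Sigma_t$.
\item Draw $T_n\sim\N\big(t+n_2^{-1}\sum_{i>n_1}\psi_t(x_i),\ nn_2^{-2}N_t\big)$ and release $(t_n,T_n)$.
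\end{enumerate}
\end{enumerate}

\begin{theorem}[Attainment]\label{th:attain}
This mechanism is $(\mu/\sqrt n)$-GDP for every $n$. The sizes $n_1$ can be chosen so that the following holds under $P_{\theta_n}^n$ whenever $\theta_n\to\theta$ in $K$. The pilot $t_n$ tends to $\theta$ in probability. The total variation distance between $\N(0,\Sigma_{t_n})$ and the conditional law of $\sqrt n(T_n-\theta_n)$ given $t_n$ tends to zero in probability.
\end{theorem}

\begin{corollary}\label{cor:sharp}
Fix $K$ and $\eta>0$. Given $W$, or given $a$ and $\ell$, there are $(\mu/\sqrt n)$-GDP mechanisms whose risk in Theorem~\ref{th:vector}(b), or in Theorem~\ref{th:scalar}, is within $\eta$ of the lower bound at every interior point $\theta_0$ of $K$.
\end{corollary}

\subsection{The Optimal Weights Are Record-Indexed}

For a scalar parameter the bound has a closed form. We suppress $\theta$ in the notation.

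\begin{proposition}\label{pr:weights}
Let $k=1$. There are unique numbers $l<0<u$ with
\[
P(s-u)_+=P(l-s)_+=(u-l)/\mu^2.
\]
Let $\alpha(x)$ equal $u/s(x)$ if $s(x)>u$, equal $l/s(x)$ if $s(x)<l$, and equal $1$ otherwise. Put $I^{\mu}=P[\alpha s^2]$. Then $\C=[1/I^\mu,\infty)$. Up to null sets, only $\psi=\alpha s/I^\mu$ attains the minimum.
\end{proposition}

With this choice and $\alpha_i=\alpha(x_i)$, all evaluated at the pilot, Step 2 draws from
\[
\xi^{\boldsymbol\alpha}(\theta\mid\mathbf x)\propto\exp\Big\{\beta\Big[(\theta-t)\sum_{i>n_1}\alpha_i s_t(x_i)-\frac{n_2I^\mu}{2}(\theta-t)^2\Big]\Big\},\qquad \beta=\frac{n_2\,\mu^2I^\mu}{n\,(u-l)^2}.
\]
This is a quadratic version of \eqref{eq:pp} with weights $\beta\alpha_i$ and a flat prior. It keeps the gradient of the weighted log-likelihood at $t$ and fixes the curvature in advance. The randomness of the draw supplies all the privacy for the second block.

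A common weight leaves the influence function proportional to the score. This is infeasible when the score is unbounded. By Proposition~\ref{pr:weights}, it is optimal only when the score takes a single positive and a single negative value. So the preference of Savitsky et al.\ (2022) for record-indexed weights is correct. The optimal weights are determined by the score, whereas theirs are determined by the magnitude of the log-likelihood.

\section{Local and Global Guarantees}\label{sec:local}

Suppose that, outside a set of databases of probability $\pi$, deleting any one record changes the output law by at most $\mu'$ in the Gaussian sense, in both directions. Since $G_{\mu'}\circ G_{\mu'}=G_{2\mu'}$, we then have $\E\,\delta_{2\mu'}(M(X),M(X'))\le2\pi$. Definition~\ref{def:asy} therefore covers local leave-one-out guarantees.

The lower bounds hold under such local guarantees, while Theorem~\ref{th:attain} attains them under a global one. A relaxation with failure probability $o(n^{-1/2})$ thus gains nothing to first order. This rate cannot be weakened.

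\begin{proposition}\label{pr:critical}
Let $P_\theta=\N(\theta,1)$, $n\ge2$ and $0<w\le1$. Let $M_n$ round the sample mean to the nearest multiple of $w/\sqrt n$. For every $\theta$,
\[
\Pr\{M_n(X)\ne M_n(X')\}\le\frac{4}{w\sqrt n},\qquad n\,\E_\theta(M_n(X)-\theta)^2\le(1+w/2)^2 .
\]
\end{proposition}

In this model $1/I^\mu>1$ for every $\mu$. For small fixed $w$, the rounded mean beats the efficiency bound while $\pi_n=O(n^{-1/2})$. If $\sqrt n\pi_n$ may diverge, then taking $w\to0$ slowly makes a deterministic rule fully efficient with nominal privacy loss zero. The order $n^{-1/2}$ that Savitsky et al.\ (2022) report for their failure probability is the critical one.

\section{Application to Synthetic Databases}\label{sec:app}

A synthetic database is most useful when analysts can treat it as a real sample. We ask how large it can be if its law must be close to $P_\theta^m$ in total variation. Define
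\[
c_\mu(\theta)=\sup\{c>0:(cI_\theta)^{-1}\in\C(\theta)\}.
\]

\begin{theorem}[Size of a private synthetic sample]\label{th:synth}
Let $c>0$ and $m=\lfloor cn\rfloor$. For a mechanism with output in $\X^m$, let $Q_{n,\theta}$ be the law of the output when $X\sim P_\theta^n$.
\begin{enumerate}
\item[(a)] If the mechanisms are asymptotically $\mu$-private at $\theta_0$, and $\TV(Q_{n,\theta_{n,h}},P_{n,h}^m)\to0$ for every $h$, then $c\le c_\mu(\theta_0)$.
\item[(b)] If $K$ is compact and $c<\inf_K c_\mu$, there are $(\mu/\sqrt n)$-GDP mechanisms with
\[
\sup_{\theta\in K}\TV(Q_{n,\theta},P_\theta^m)\to0 .
\]
\end{enumerate}
\end{theorem}

Under (b), every test and confidence set that is valid for $m$ real records remains asymptotically valid for the synthetic records, with no combining rule. The synthesizer simulates from the fitted model and favors databases whose score at the fitted value is small. This idea is related to the one-step synthesizer of Awan and Cai (2020).

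\subsection{A Normal Mean}

For $k=1$, Proposition~\ref{pr:weights} gives $c_\mu=I^\mu/I$. For $\N(\theta,1)$ we have $l=-u$ and
\[
\Phi'(u)-u\{1-\Phi(u)\}=2u/\mu^2,\qquad c_\mu=2\Phi(u)-1 .
\]
The retained fraction of the sample equals the fraction of records that are not downweighted. Table~\ref{tab} gives some values.

\begin{table}[h]
\centering
\caption{Clipping point and retained fraction for a normal mean under $(\mu/\sqrt n)$-GDP.}\label{tab}
\begin{tabular}{cccccc}\hline
$\mu$&1&2&4&8&16\\ \hline
$u$&0.16&0.44&0.86&1.34&1.80\\
$c_\mu$&0.13&0.34&0.61&0.82&0.93\\ \hline
\end{tabular}
\end{table}

\subsection{A Contingency Table}

Consider the saturated multinomial model with positive cell probabilities $p_j$, parametrized by all but one of them. The first two conditions in \eqref{eq:feas} force $\psi$ to be the centered vector of cell indicators, so $P\psi\psi^\top=I^{-1}$. By Theorem~\ref{th:vector}, adding suitably correlated Gaussian noise to the counts is asymptotically optimal among all mechanisms.

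To reach covariance $(cI)^{-1}$ we need $N=(c^{-1}-1)I^{-1}$. For $j\ne j'$ we have $(\psi(j)-\psi(j'))^\top I(\psi(j)-\psi(j'))=1/p_j+1/p_{j'}$. Hence
\[
c_\mu=\Big\{1+\frac1{\mu^2}\Big(\frac1{p_{(1)}}+\frac1{p_{(2)}}\Big)\Big\}^{-1},
\]
where $p_{(1)}$ and $p_{(2)}$ are the two smallest cell probabilities.

\section{Conclusion}\label{sec:conclusion}

In a regular parametric model, the set $\C(\theta)$ describes the first-order cost of Gaussian differential privacy. It determines the attainable covariances, the local minimax risks, and the size of the largest faithful synthetic sample. A Gaussian pseudo posterior attains these limits under a worst-case guarantee.

Our results are asymptotic and hold in fixed dimension. Pure $(\mu/\sqrt n)$-differential privacy implies $\mu^2/(2n)$-zCDP, so Theorem~\ref{th:vector} gives a lower bound for it, but we do not determine its exact constant. We also do not prove a worst-case guarantee for \eqref{eq:pp} itself, only for its quadratic version.

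\section*{References}
{\small
\begin{list}{}{\leftmargin1.5em\itemindent-1.5em\itemsep0pt}
\item M. Afzali, H. Ashtiani, A. Bie, G. Kamath, P. Liu, A. Mouzakis, and V. Singhal (2026). Actually, all learnable distribution classes are privately learnable. arXiv:2610.28878.
\item M. Avella-Medina (2021). Privacy-preserving parametric inference: a case for robust statistics. \emph{J. Amer. Statist. Assoc.} 116.
\item J. Awan and Z. Cai (2020). One step to efficient synthetic data. arXiv:2006.02397.
\item P. Bickel, C. Klaassen, Y. Ritov, and J. Wellner (1993). \emph{Efficient and Adaptive Estimation for Semiparametric Models}. Johns Hopkins University Press.
\item S. Bobkov (1997). An isoperimetric inequality on the discrete cube, and an elementary proof of the isoperimetric inequality in Gauss space. \emph{Ann. Probab.} 25.
\item M. Bun and T. Steinke (2016). Concentrated differential privacy: simplifications, extensions, and lower bounds. \emph{TCC}.
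\item T. Cai, Y. Wang, and L. Zhang (2021). The cost of privacy: optimal rates of convergence for parameter estimation with differential privacy. \emph{Ann. Statist.} 49.
\item C. Canonne, G. Kamath, A. McMillan, A. Smith, and J. Ullman (2019). The structure of optimal private tests for simple hypotheses. \emph{STOC}.
\item K. Chaudhuri and D. Hsu (2012). Convergence rates for differentially private statistical estimation. \emph{ICML}.
\item C. Dimitrakakis, B. Nelson, Z. Zhang, A. Mitrokotsa, and B. Rubinstein (2017). Differential privacy for Bayesian inference through posterior sampling. \emph{JMLR} 18.
\item J. Dong, A. Roth, and W. Su (2022). Gaussian differential privacy. \emph{J. Roy. Statist. Soc. B} 84.
\item C. Dwork and J. Lei (2009). Differential privacy and robust statistics. \emph{STOC}.
\item C. Dwork, F. McSherry, K. Nissim, and A. Smith (2006). Calibrating noise to sensitivity in private data analysis. \emph{TCC}.
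\item J. Foulds, J. Geumlek, M. Welling, and K. Chaudhuri (2016). On the theory and practice of privacy-preserving Bayesian data analysis. \emph{UAI}.
\item R. Gill and B. Levit (1995). Applications of the van Trees inequality: a Bayesian Cram\'er--Rao bound. \emph{Bernoulli} 1.
\item R. Hall, A. Rinaldo, and L. Wasserman (2013). Random differential privacy. \emph{J. Privacy and Confidentiality} 4.
\item P. Huber (1965). A robust version of the probability ratio test. \emph{Ann. Math. Statist.} 36.
\item A. McMillan, A. Smith, and J. Ullman (2022). Instance-optimal differentially private estimation. arXiv preprint.
\item A. Nikolov and H. Tang (2024). General Gaussian noise mechanisms and their optimality for unbiased mean estimation. \emph{ITCS}.
\item H. Rieder (1994). \emph{Robust Asymptotic Statistics}. Springer.
\item T. Savitsky, M. Williams, and J. Hu (2022). Bayesian pseudo posterior mechanism under asymptotic differential privacy. \emph{JMLR} 23; arXiv:1909.11796.
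\item A. Smith (2011). Privacy-preserving statistical estimation with optimal convergence rates. \emph{STOC}.
\item L. Steinberger (2024). Efficiency in local differential privacy. \emph{Ann. Statist.} 52.
\item Y.-X. Wang, S. Fienberg, and A. Smola (2015). Privacy for free: posterior sampling and stochastic gradient Monte Carlo. \emph{ICML}.
\end{list}}

\appendix
\section{Proofs for Results in Sections \ref{sec:theory}--\ref{sec:app}}\label{app}

We use two standard consequences of Assumption~\ref{ass:reg} (Bickel et al., 1993, Section 2.1).

First, $\theta\mapsto p_\theta$ is continuously differentiable into $L^1(\nu)$ with derivative $s_\theta p_\theta$. So $P_\theta s_\theta=0$ and, for bounded $g$,
\begin{equation}\label{eq:diff}
\nabla_\theta\E_\theta g(X)=\E_\theta\Big[g(X)\sum_i s_\theta(X_i)\Big].
\end{equation}

Second, let $S_{m,\theta}=m^{-1/2}I_\theta^{-1/2}\sum_{i\le m}s_\theta(Y_i)$. Let $\theta_m\to\theta$ and $t_m=\theta_m+I_\theta^{-1/2}h/\sqrt m$. Under $P_{\theta_m}^m$, with $S=S_{m,\theta_m}$,
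\begin{equation}\label{eq:lan}
S\Rightarrow\N(0,\Id),\qquad \log\frac{p^m_{t_m}}{p^m_{\theta_m}}=h^\top S-\frac{|h|^2}2+o_P(1),\qquad S_{m,t_m}=S-h+o_P(1).
\end{equation}

\subsection{Enabling Lemmas}

Let $J(p)=\Phi'(\Phi^{-1}(p))$, with $J(0)=J(1)=0$. For $Z\sim\N(0,1)$ we have $J(p)=\E[Z\,\mathbf 1\{Z>-\Phi^{-1}(p)\}]$. For a bounded real function $f$, put $\Gamma_Q(f)=\int J(Q(f>y))\,dy$.

\begin{lemma}\label{lm:one}
We have $\Gamma_Q(f)\le\sd_Q(f)\le\osc(f)$ and, for all $\epsilon\ge0$,
\[
Q'f-Qf\le\epsilon\,\Gamma_Q(f)+\osc(f)\{\delta_\epsilon(Q,Q')+\epsilon^2\}.
\]
\end{lemma}

\begin{proof}
Taylor's theorem gives $G_\epsilon(p)\le p+\epsilon J(p)+\epsilon^2$. Apply this and the definition of $\delta_\epsilon$ to the events $\{f>y\}$, and integrate over $\inf f<y<\sup f$. This gives the display.

Let $U$ be a nondecreasing function of $Z$ with the law that $f$ has under $Q$. Then $J(Q(f>y))=\E[Z\mathbf 1\{U>y\}]$. Integrating, $\Gamma_Q(f)=\E[ZU]\le\sd_Q(f)$.
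\end{proof}

Now let $f$ be a bounded vector-valued function of the output of $M_n$, and fix $\theta$. Write $P=P_\theta$ and $\bar f(\mathbf x)=\E[f\mid X=\mathbf x]$. Define
\[
\psi(z)=n^{-1/2}\sum_i\{\E[\bar f(X)\mid X_i=z]-\E f\},\qquad N=\E\Cov(f\mid X),\qquad \gamma(a)=\E\,\Gamma_{M_n(X)}(a^\top f).
\]
By Lemma~\ref{lm:one} and Jensen's inequality, $\gamma(a)\le\sqrt{a^\top Na}$.

\begin{lemma}[Projection]\label{lm:proj}
The following hold.
\begin{enumerate}
\item[(i)] $\Cov(f)\succeq P\psi\psi^\top+N$.
\item[(ii)] $\E[f\,n^{-1/2}\sum_i g(X_i)]=P[\psi g]$ for every $g\in L^2(P)$ with $Pg=0$.
\item[(iii)] For measurable $B,B'\subset\X$ and $e_n=\sqrt n\,\pi_n(\theta)+(\mu+\mu^2)/\sqrt n$,
\[
P[a^\top\psi\mathbf 1_{B'}]\,P(B)-P[a^\top\psi\mathbf 1_{B}]\,P(B')\le\mu\,\gamma(a)\,P(B)P(B')+\osc(a^\top f)\,e_n .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi_i(z)=\E[\bar f(X)\mid X_i=z]-\E f$. The variables $\psi_i(X_i)$ are orthogonal projections of $\bar f(X)-\E f$ onto mutually orthogonal subspaces. Hence $\Cov(\bar f)\succeq\sum_iP\psi_i\psi_i^\top\succeq P\psi\psi^\top$, where the last step is the Cauchy--Schwarz inequality. Adding $N$ gives (i). For (ii), condition the $i$th term on $X_i$.

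For (iii), let $j$ be the random index at which $X$ and $X'$ differ. The left side equals
\[
\sqrt n\;\E\big[a^\top\{\bar f(X')-\bar f(X)\}\,\mathbf 1_B(X_j)\mathbf 1_{B'}(X'_j)\big].
\]
Apply Lemma~\ref{lm:one} with $\epsilon=\mu/\sqrt n$, and let $\hat P$ be the empirical measure of $X$. The expression is at most
\[
\mu P(B')\,\E\big[\Gamma_{M_n(X)}(a^\top f)\,\hat P(B)\big]+\osc(a^\top f)\{\sqrt n\,\pi_n(\theta)+\mu^2/\sqrt n\}.
\]
Finally, $\E|\hat P(B)-P(B)|\le n^{-1/2}$ and $0\le\Gamma\le\osc(a^\top f)$.
\end{proof}

In the next two lemmas, $M_n$ is asymptotically $\mu$-private at $\theta_0$ and $f_n$ are functions of its output, bounded uniformly in $n$. We write $\psi_{n,h}$, $N_{n,h}$ and $\gamma_{n,h}$ for the quantities above at $\theta_{n,h}$.

\begin{lemma}[Limits]\label{lm:limit}
Let $\lambda_n$ be probability measures on $\{|h|\le R\}$. Along a subsequence, there is a function $\psi\in L^2(P_0)$ with $P_0\psi=0$ such that the following hold.
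\begin{enumerate}
\item[(i)] $\int P_{n,h}[\psi_{n,h}\,g]\,d\lambda_n\to P_0[\psi g]$ for bounded $g$, and $\int P_{n,h}[\psi_{n,h}s_{n,h}^\top]\,d\lambda_n\to P_0[\psi s_0^\top]$.
\item[(ii)] $P_0(a^\top\psi)^2\le\liminf\int P_{n,h}(a^\top\psi_{n,h})^2\,d\lambda_n$ for all $a$.
\item[(iii)] $\osc(a^\top\psi)\le\mu\limsup\int\gamma_{n,h}(a)\,d\lambda_n$ for all $a$. In particular, $\psi$ is bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lm:proj}(i), the functions $\psi_{n,h}\sqrt{p_{n,h}}$ are uniformly bounded in $L^2(\nu)$. So $u_n=\int\psi_{n,h}\sqrt{p_{n,h}}\,d\lambda_n$ has a weakly convergent subsequence, with limit $u$. Put $\psi=u/\sqrt{p_0}$ on $\{p_0>0\}$.

Uniformly over $|h|\le R$, we have $g\sqrt{p_{n,h}}\to g\sqrt{p_0}$ and $s_{n,h}\sqrt{p_{n,h}}\to s_0\sqrt{p_0}$ in $L^2(\nu)$. This gives (i), and $g=1$ gives $P_0\psi=0$. Jensen's inequality and weak lower semicontinuity of the norm give (ii).

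Let $\bar\gamma(a)$ be the upper limit in (iii). Average Lemma~\ref{lm:proj}(iii) over $\lambda_n$ and pass to the limit, using (i) and $e_n\to0$. For all $B$ and $B'$,
\[
P_0[a^\top\psi\mathbf 1_{B'}]P_0(B)-P_0[a^\top\psi\mathbf 1_B]P_0(B')\le\mu\bar\gamma(a)P_0(B)P_0(B').
\]
Take $B'=\{a^\top\psi>y'\}$ and $B=\{a^\top\psi<y\}$. If both have positive probability, then $y'-y\le\mu\bar\gamma(a)$. Thus any two points $r,r'$ in the support of the law of $\psi$ satisfy $a^\top(r'-r)\le\mu\bar\gamma(a)$. Redefine $\psi$ on a $P_0$-null set so that all its values lie in this support. Then (iii) holds.
\end{proof}

Fix a continuously differentiable density $\lambda$ supported in the unit ball, with $C_\lambda^2=\int|\nabla\lambda|^2/\lambda<\infty$. Put $\lambda_R(h)=R^{-k}\lambda(h/R)$.

\begin{lemma}[Bayes risk]\label{lm:bayes}
Let $f_n$ take values in $\R^k$, and let $\Omega$ be a limit point of
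\[
\Omega_n=\int\E_{n,h}(f_n-h)(f_n-h)^\top\lambda_R(h)\,dh .
\]
If $C_\lambda\sqrt{\tr\Omega}<R$, there is a matrix $A$ with $\|A-\Id\|\le C_\lambda\sqrt{\tr\Omega}/R$ and $A^{-1}\Omega A^{-\top}\in\C(\theta_0)$.
\end{lemma}

\begin{proof}
Pass to a subsequence along which $\Omega_n\to\Omega$, $\int N_{n,h}\lambda_R\to N$, and Lemma~\ref{lm:limit} applies with the prior $\lambda_R$. Lemma~\ref{lm:proj}(i) and Lemma~\ref{lm:limit}(ii) give $\Omega\succeq P_0\psi\psi^\top+N$. Since $\gamma_{n,h}(a)\le\sqrt{a^\top N_{n,h}a}$, Jensen's inequality and Lemma~\ref{lm:limit}(iii) give $\osc(a^\top\psi)\le\mu\sqrt{a^\top Na}$.

Let $b_n(h)=\E_{n,h}f_n$. By \eqref{eq:diff} and Lemma~\ref{lm:proj}(ii), its Jacobian is $P_{n,h}\psi_{n,h}s_{n,h}^\top$. Integration by parts gives
\[
\int P_{n,h}[\psi_{n,h}s_{n,h}^\top]\,\lambda_R(h)\,dh-\Id=-\int(b_n(h)-h)\nabla\lambda_R(h)^\top dh .
\]
By the Cauchy--Schwarz inequality, the right side has norm at most $C_\lambda\sqrt{\tr\Omega_n}/R$. By Lemma~\ref{lm:limit}(i), the left side tends to $A-\Id$, where $A=P_0\psi s_0^\top$.

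So $A$ is invertible and $(A^{-1}\psi,A^{-1}NA^{-\top})$ is feasible at $\theta_0$. The claim follows because $\C(\theta_0)$ is closed upward.
\end{proof}

\subsection{Proof of Theorem~\ref{th:vector}}

(a) Let $Y\sim L$. Let $f_n$ be the projection of $\sqrt n(T_n-\theta_0)$ onto the ball of radius $H\ge R$, and call this projection $\Pi_H$. By bounded convergence,
\[
\Omega_n\to\int\E\,(\Pi_H(Y+h)-h)(\Pi_H(Y+h)-h)^\top\lambda_R(h)\,dh .
\]
Since $|\Pi_H(Y+h)-h|\le|Y|$, this limit tends to $\E YY^\top$ as $H\to\infty$. Choose $H=H(R)$ large and let $R\to\infty$. Lemma~\ref{lm:bayes} then gives elements of $\C(\theta_0)$ converging to $\E YY^\top$.

(b) Call the left side $r$, and assume it is finite. Fix $R$. Project $\sqrt n(T_n-\theta_0)$ onto $\{|h|\le R\}$ in the norm defined by $W$, and call the result $f_n$. For $|h|\le R$, projection does not increase the loss, and the loss of $f_n$ is at most $B=4R^2\|W\|$.

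Taking nearly optimal $T_n$, we obtain a limit point $\Omega_R$ with $\tr(W\Omega_R)\le r$. These matrices are bounded because $W$ is positive definite. For large $R$, Lemma~\ref{lm:bayes} gives $A_R\to\Id$ with
\[
V_W(\theta_0)\le\tr(WA_R^{-1}\Omega_RA_R^{-\top})\le r+o(1)\qquad(R\to\infty).\eqno\qed
\]

\paragraph{Remark on zCDP.} If $M_n$ is $\mu^2/(2n)$-zCDP, neighboring output laws satisfy $\chi^2(Q'\|Q)\le e^{\mu^2/n}-1$. The Cauchy--Schwarz inequality gives
\[
Q'f-Qf\le(\mu/\sqrt n)\sd_Q(f)+O(n^{-3/2})\osc(f).
\]
This replaces Lemma~\ref{lm:one}, with $\sd$ in place of $\Gamma$. The proof of Theorem~\ref{th:vector} uses $\Gamma$ only through the bound $\Gamma\le\sd$, so it goes through unchanged.

\subsection{Proof of Theorem~\ref{th:scalar}}

Write $v=v_a(\theta_0)$ and $\kappa=v^{-1/2}$. For bounded $\phi$ with $P_0\phi=0$, put $\|\phi\|_\mu^2=P_0\phi^2+\osc(\phi)^2/\mu^2$.

\emph{Step 1: a least favorable direction.} The set $\{P_0\phi s_0:\|\phi\|_\mu\le1\}$ is bounded, convex and symmetric, and it contains a neighborhood of $0$. By \eqref{eq:va}, $\kappa a$ lies on its boundary. A supporting hyperplane there gives a vector $b$ with
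\begin{equation}\label{eq:dual}
a^\top b=1,\qquad |P_0[\phi\,b^\top s_0]|\le\kappa\|\phi\|_\mu\quad\text{for all such }\phi .
\end{equation}
Let $Q_{n,t}$ be the law of the output under $\theta_{n,tb}$, for $t\in\R$.

\emph{Step 2: a differential inequality.} We claim that, uniformly over events $E$ and over $t$ in bounded sets,
\begin{equation}\label{eq:ode}
\Big|\frac{d}{dt}Q_{n,t}(E)\Big|\le\kappa\,J(Q_{n,t}(E))+o(1).
\end{equation}
It suffices to treat sequences $E_n$ and bounded $t_n$ with $Q_{n,t_n}(E_n)\to p$, and we may pass to subsequences. Take $f_n=\mathbf 1_{E_n}$, and let $\lambda_n$ be the point mass at $t_nb$. Here $\gamma_{n,t_nb}(1)=\E J(\bar f_n(X))$, and we may assume this converges to some $\gamma$.

Lemma~\ref{lm:limit} gives a bounded $\phi$ with $\osc(\phi)\le\mu\gamma$. By \eqref{eq:diff} and Lemma~\ref{lm:proj}(ii), the derivative in \eqref{eq:ode} tends to $P_0[\phi\,b^\top s_0]$. Put $\sigma^2=P_0\phi^2+\gamma^2$, so that $\|\phi\|_\mu\le\sigma$. In view of \eqref{eq:dual}, it remains to show that $\sigma\le J(p)$. We may assume $\sigma>0$.

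Let $Z\sim\N(0,1)$ be independent of $X$, and define
\[
A_n=\{Z>-\Phi^{-1}(\bar f_n(X))\},\qquad Y_n=n^{-1/2}\sum_i\{\phi(X_i)-P_{n,t_nb}\phi\}+\gamma Z .
\]
Then $\Pr(A_n\mid X)=\bar f_n(X)$ and $\E[Z\mathbf 1_{A_n}\mid X]=J(\bar f_n(X))$. Hence $\Pr(A_n)\to p$. Lemma~\ref{lm:proj}(ii) and Lemma~\ref{lm:limit}(i) give
\[
\E[Y_n\mathbf 1_{A_n}]\to P_0\phi^2+\gamma^2=\sigma^2 .
\]
Also $Y_n\Rightarrow\N(0,\sigma^2)$, with bounded second moments. For every real $y$,
\[
\E[Y_n\mathbf 1_{A_n}]\le\E(Y_n-y)_++y\Pr(A_n)\to\E(\sigma Z-y)_++yp .
\]
The infimum of the right side over $y$ is $\sigma J(p)$. So $\sigma^2\le\sigma J(p)$, which proves \eqref{eq:ode}.

\emph{Step 3: total variation.} For any events $E_n$, the functions $t\mapsto Q_{n,t}(E_n)$ are uniformly Lipschitz on bounded intervals. By \eqref{eq:ode}, every locally uniform limit $q$ satisfies $|q'|\le\kappa J(q)$ almost everywhere. So $\Phi^{-1}(q)$ is $\kappa$-Lipschitz on each interval where $0<q<1$. In particular, $q$ cannot reach $0$ or $1$ unless it is constant. It follows that for $x>0$,
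\begin{equation}\label{eq:tv}
\limsup_n\TV(Q_{n,t},Q_{n,t+2x})\le2\Phi(\kappa x)-1 .
\end{equation}

\emph{Step 4: estimation.} Put $U=\sqrt n(T_n-a^\top\theta_0)$. Its target under $Q_{n,t}$ is $t$. We have
\[
Q_{n,t}(|U-t|<x)\le Q_{n,t}(U\le t+x)-Q_{n,t}(U\le t-x).
\]
Average over $t\in[-R,R]$, and shift $t$ by $2x$ in the last term. This gives
\[
\frac1{2R}\int_{-R}^R Q_{n,t}(|U-t|<x)\,dt\le\frac1{2R}\int_{-R}^R\TV(Q_{n,t},Q_{n,t+2x})\,dt+\frac xR .
\]
The right side does not depend on the estimator. By \eqref{eq:tv} and bounded convergence, the averaged probability of $|U-t|\ge x$ is at least $\Pr(\sqrt v|Z|\ge x)-x/R-o(1)$.

The same averaging works for all $x$, so the bound extends to losses $\sum_jc_j\mathbf 1\{\,\cdot\ge x_j\}$ with finitely many $c_j\ge0$. Let $R\to\infty$, and approximate $\ell$ from below by such losses. \qed

\subsection{Proofs of Theorem~\ref{th:attain} and Corollary~\ref{cor:sharp}}

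\begin{lemma}\label{lm:pilot}
For compact $K\subset\Theta$, there are a bounded $F$ and a constant $C$ with $|\theta-\theta'|\le C|P_\theta F-P_{\theta'}F|$ on $K$.
\end{lemma}

\begin{proof}
Let $(\psi,N)$ be feasible at a point of $K$. On a small open ball around that point, the Jacobian of $\theta\mapsto P_\theta\psi$ is within $1/2$ of $\Id$. So $|P_\theta\psi-P_{\theta'}\psi|\ge|\theta-\theta'|/2$ on the ball. Cover $K$ by finitely many such balls.

The pairs in $K\times K$ that share no ball form a compact set off the diagonal. By identifiability, continuity and compactness, finitely many indicator functions separate all these pairs by a fixed amount. Let $F$ list these indicators and the functions $\psi$.
\end{proof}

\paragraph{Proof of Theorem~\ref{th:attain}.}
\emph{Privacy.} If the changed record is in the first block, then $\hat F$ is a Gaussian mechanism with Mahalanobis sensitivity at most $\mu/\sqrt n$. The release is obtained from $\hat F$ by a randomization common to both databases.

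If the changed record is in the second block, the law of $t$ is unchanged. The last condition in \eqref{eq:feas} gives $|N_t^{-1/2}(\psi_t(z)-\psi_t(z'))|\le\mu$ for all $z,z'$. So, given $t$, the draw $T_n$ has Mahalanobis sensitivity at most $\mu/\sqrt n$. Concavity of $G_{\mu/\sqrt n}$ preserves the guarantee on averaging over $t$. The same two cases give $\mu^2/(2n)$-zCDP.

\emph{Uniform bounds.} The matrices $N_t\preceq\Sigma_t$ are bounded, so the $\psi_t$ are uniformly bounded by \eqref{eq:feas}. For a unit vector $a$,
\[
1=P_t[(a^\top\psi_t)(a^\top s_t)]\le\mu\sqrt{a^\top N_ta}\,\sqrt{a^\top I_ta}.
\]
So the eigenvalues of $N_t$ are bounded away from zero on $K$.

\emph{Bias.} Let $\rho$ be a modulus of continuity of $\theta\mapsto s_\theta p_\theta\in L^1(\nu)$ on a compact neighborhood of $K$ in $\Theta$. Choose $\omega_n\to\infty$ so slowly that $\omega_n^2/\sqrt n\to0$ and $\omega_n^2\rho(\omega_n^2/\sqrt n)\to0$. Take $n_1=\lceil n/\omega_n\rceil$.

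Then $|\hat F-P_{\theta_n}F|=O_P(\omega_n/\sqrt n)$. By Lemma~\ref{lm:pilot}, $|t_n-\theta_n|\le\omega_n^2/\sqrt n$ with probability tending to one. For any $t$ in this range, integrate the Jacobian of $\theta\mapsto P_\theta\psi_t$ from $t$ to $\theta_n$, and use \eqref{eq:feas}. We obtain
\[
P_{\theta_n}\psi_t=\theta_n-t+O\big(|\theta_n-t|\,\rho(|\theta_n-t|)\big)=\theta_n-t+o(n^{-1/2}).
\]

\emph{Limit law.} Given such a $t$,
\[
\sqrt n(T_n-\theta_n)=\frac{\sqrt n}{n_2}\sum_{i>n_1}\{\psi_t(X_i)-P_{\theta_n}\psi_t\}+\frac n{n_2}N_t^{1/2}Z+o(1),
\]
where $Z\sim\N(0,\Id)$ is independent of the sum. The summands are uniformly bounded, with covariance $P_t\psi_t\psi_t^\top+o(1)$.

Take any deterministic sequence of such $t$, and pass to a subsequence along which $\Sigma_t$ and $N_t$ converge. The central limit theorem applies to the sum. The limit of $N_t$ is positive definite, so the convolved densities converge pointwise. Scheff\'e's lemma then gives convergence in total variation to $\N(0,\lim\Sigma_t)$. \qed

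\paragraph{Proof of Corollary~\ref{cor:sharp}.}
Let $(\psi,N)$ be feasible at $\theta$, and put $A=P_t\psi s_t^\top$. As $t\to\theta$ we have $A\to\Id$. The pair $(A^{-1}(\psi-P_t\psi),A^{-1}NA^{-\top})$ is then feasible at $t$, and its covariance converges to that of $(\psi,N)$. Hence $V_W$ is upper semicontinuous, and so bounded on $K$. The same adjustment applied to $\phi$ shows this for $v_a$.

For quadratic loss, choose $\Sigma_t$ with $\tr(W\Sigma_t)\le V_W(t)+\eta$. These matrices are bounded on $K$. Theorem~\ref{th:attain} and upper semicontinuity bound the limiting truncated risk by $V_W(\theta_0)+\eta$.

For a scalar target, reparametrize linearly so that $a$ is the first coordinate vector. Fix $\eta'>0$. Start from a bounded family of feasible pairs. Replace the first coordinate of $\psi_t$ by a function $\phi_t$ whose value in \eqref{eq:va} is at most $v_a(t)+\eta'$. Let $N_t$ be diagonal, with first entry $(1+\eta')\osc(\phi_t)^2/\mu^2$ and all other entries equal to a large constant.

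This is a bounded family of feasible pairs, with $a^\top\Sigma_ta\le(1+\eta')(v_a(t)+\eta')$. Apply Theorem~\ref{th:attain} and upper semicontinuity. The map $v\mapsto\E\ell(\sqrt v|Z|)$ is nondecreasing and uniformly continuous on compact subsets of $(0,\infty)$. Also $v_a(t)\ge a^\top I_t^{-1}a$ is bounded away from zero on $K$. So a small enough $\eta'$ works at all $\theta_0$. \qed

\subsection{Proof of Proposition~\ref{pr:weights}}

For $0<r\le Ps_+$, define $u(r)$ and $l(r)$ by $P(s-u)_+=P(l-s)_+=r$. The difference $u(r)-l(r)$ is continuous and strictly decreasing, and it vanishes at $r=Ps_+$. So exactly one $r$ satisfies $u-l=\mu^2r$, and for it $l<0<u$.

The function $\phi=\alpha s$ is $s$ clipped to $[l,u]$. The positive and negative parts of $s-\phi$ each have integral $r$. Hence $P\phi=0$ and
\[
I^\mu=P\phi s=P\phi^2+(u-l)r=P\phi^2+\mu^2r^2 .
\]
For any feasible $(\psi,N)$, the Cauchy--Schwarz inequality gives
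\[
1=P\psi\phi+P\psi(s-\phi)\le\sqrt{P\psi^2\,P\phi^2}+r\osc(\psi)\le\sqrt{P\psi^2+N}\,\sqrt{I^\mu}.
\]
Equality forces $\psi$ to be proportional to $\phi$. It holds for $\psi=\phi/I^\mu$ and $N=(u-l)^2/(\mu I^\mu)^2$. \qed

\subsection{Proof of Proposition~\ref{pr:critical}}

Condition on the replaced record and its replacement. This fixes the change $\Delta$ in the sample mean, and $\E|\Delta|\le2/n$. The sample mean is then normal with variance $(n-1)/n^2$, so its density is unimodal and at most $\sqrt n$.

The sum of this density over any grid of mesh $w/\sqrt n$ is at most $\sqrt n/w+\sqrt n\le2\sqrt n/w$. The rounded value therefore changes with conditional probability at most $2|\Delta|\sqrt n/w$, which gives the first bound. The second is the triangle inequality in $L^2$. \qed

\subsection{Proof of Theorem~\ref{th:synth}}

(a) From the synthetic records $Y_1,\dots,Y_m$, form $T_n=\theta_0+m^{-1}I_0^{-1}\sum_is_0(Y_i)$. For real records drawn from $P_{n,h}$, \eqref{eq:lan} and Le Cam's third lemma give
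\[
\sqrt n(T_n-\theta_{n,h})\Rightarrow\N(0,(cI_0)^{-1}).
\]
By hypothesis the same holds for the synthetic records. Theorem~\ref{th:vector}(a) places $(cI_0)^{-1}$ in the closure of $\C(\theta_0)$. Upward closure then gives $(c'I_0)^{-1}\in\C(\theta_0)$ for all $c'<c$.

(b) Choose $c<c'<\inf_Kc_\mu$ and put $\tau=1-c/c'$. Obtain $T_n$ from Theorem~\ref{th:attain} with $\Sigma_t=(c'I_t)^{-1}$. Given $T_n=t\in\Theta$, draw the synthetic database from the density proportional to
\[
p_t^m(y)\,w(S_{m,t}(y)),\qquad w(z)=\exp\Big\{-\frac{1-\tau}{2\tau}|z|^2\Big\}.
\]
This can be done by rejection sampling from $P_t^m$. If $T_n\notin\Theta$, release a fixed database. This step does not use the confidential data, so privacy is preserved.

By compactness, it suffices to consider $\theta_n\to\theta$ in $K$. Let $\varphi_v$ be the density of $\N(0,v\,\Id)$. By Theorem~\ref{th:attain}, the law of $\sqrt m\,I_\theta^{1/2}(T_n-\theta_n)$ converges in total variation to the one with density $\varphi_{1-\tau}$. At a cost of $o(1)$, we may therefore take $T_n=\theta_n+I_\theta^{-1/2}h/\sqrt m$ with $h\sim\varphi_{1-\tau}$.

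For fixed $h$, let $q_{n,h}$ be the density, with respect to $P_{\theta_n}^m$, of the absolutely continuous part of the output law. Write $S=S_{m,\theta_n}$. By \eqref{eq:lan}, the normalizing constant tends to $\int\varphi_1w$, and $\varphi_1w/\int\varphi_1w=\varphi_\tau$. Using \eqref{eq:lan} again,
\[
q_{n,h}=g_h(S)+o_P(1),\qquad g_h(z)=\varphi_\tau(z-h)/\varphi_1(z).
\]
Since $\tau<1$, the functions $g_h$ with $|h|\le H$ are uniformly bounded. With expectations under $P_{\theta_n}^m$, the total variation distance of interest is at most
\[
\E\Big(1-\int_{|h|\le H}g_h(S)\,\varphi_{1-\tau}(h)\,dh\Big)_++\int_{|h|\le H}\E\big(g_h(S)-q_{n,h}\big)_+\varphi_{1-\tau}(h)\,dh+o(1).
\]
The second term tends to zero by bounded convergence. Because $\varphi_\tau*\varphi_{1-\tau}=\varphi_1$, we have $\int g_h(z)\varphi_{1-\tau}(h)\,dh=1$ for every $z$. As $S\Rightarrow\N(0,\Id)$, the first term vanishes on letting $n\to\infty$ and then $H\to\infty$. \qed

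\end{document}
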